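\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\tr{\operatorname{tr}}
\newcommand\mmse{\operatorname{mmse}}
\newcommand\cN{\mathcal N}
\newcommand\cY{\mathcal Y}
\newcommand\be{\mathbf e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\numberwithin{equation}{section}

\begin{document}

\title{An exponentially better estimate for the packing density\\ of an arbitrary convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\delta(K)$ be the largest density of a packing of $\R^n$ by congruent copies of a convex body $K$. The classical estimate $\delta(K)\geq 4^{-n}$ has so far been improved only by polynomial factors. We prove that $\delta(K)\geq (4-c)^{-n}$ for every $n$ and every $K$, where $c>0$ is an absolute constant. The main step shows that if $K$ nearly attains equality in the Rogers--Shephard inequality, then suitable reflections $\sigma$ in subspaces of small codimension make the volume of $K-\sigma K$ exponentially smaller than $4^n|K|$.
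\end{abstract}

\section{Preliminaries}

We write $|\cdot|$ for the Euclidean norm and for volume in the appropriate dimension, $B$ for the unit ball, $h_K$ for the support function, $K^\circ$ for the polar body and $P_H$ for the orthogonal projection onto $H$. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\begin{definition}
The supremum of the densities of packings of $\R^n$ by congruent copies of $K$ is denoted by $\delta(K)$. If only translates, or only lattices of translates, are allowed, we write $\delta_T(K)$ and $\delta_L(K)$.
\end{definition}

\begin{definition}
A random vector is isotropic if it has mean zero and identity covariance. A convex body is isotropic if the uniform distribution on it is isotropic. For a centered random vector $X$ and $p\geq1$, the centroid body $Z_p(X)$ has support function $w\mapsto(\E|\langle w,X\rangle|^p)^{1/p}$.
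\end{definition}

\begin{proposition}[Rogers--Shephard inequalities, \cite{RS}]\label{RS}
For a convex body $K\subset\R^n$ and a subspace $N$ of dimension $\nu$,
$$
|K-K|\leq\binom{2n}{n}|K|,\qquad |P_{N^\perp}K|\cdot\max_x|K\cap(x+N)|\leq\binom n\nu|K|.
$$
\end{proposition}

\begin{proposition}[Dar's inequality; Liu, Lu, Sun and Yang \cite{Dar}]\label{Dar}
For convex bodies $K_1,K_2\subset\R^n$ and $M=\max_v|K_1\cap(K_2+v)|$,
$$
|K_1+K_2|^{1/n}\geq M^{1/n}+\big(|K_1||K_2|/M\big)^{1/n}.
$$
\end{proposition}

\begin{proposition}[Duality of entropy, \cite{AMS}]\label{AMS}
If an origin-symmetric convex body $L$ is covered by $M$ translates of $B$, then $B$ is covered by $M^C$ translates of $CL^\circ$.
\end{proposition}

\begin{proposition}[Fan and Pall \cite{FP}]\label{FP}
Let a real symmetric matrix $R$ have eigenvalues $\lambda_1\geq\dots\geq\lambda_n$, and let $\mu_1\geq\dots\geq\mu_{n-\nu}$ satisfy $\lambda_i\geq\mu_i\geq\lambda_{i+\nu}$. Then the $\mu_i$ are the eigenvalues of $P_HR|_H$ for some subspace $H$ of codimension $\nu$.
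\end{proposition}

For random vectors, $\Ent$ is differential entropy, $I$ is mutual information and $\|X\|_2=(\E|X|^2)^{1/2}$. Conditional entropy and information are averaged over the condition. The letter $G$ stands for a standard Gaussian vector in $\R^n$. For $G$ independent of $X$ we put
$$
\mmse_X(t)=\big\|X-\E[X\mid\sqrt tX+G]\big\|_2^2.
$$
This is a non-increasing function of $t$. Besides the chain rule and the Gibbs variational principle we use the following standard facts.

\begin{proposition}\label{info}
\begin{enumerate}
\item[(a)] \cite{Tal} A random vector with relative entropy $D$ with respect to the standard Gaussian law can be coupled with $G$ at $L^2$-distance at most $\sqrt{2D}$. Hence, if $\xi$ is standard Gaussian and $\cY$ is any random variable, one can construct from $(\xi,\cY)$ and fresh randomness a vector $G$ independent of $\cY$ with $\|G-\xi\|_2^2\leq2I(\xi;\cY)$. In particular, $|\E\langle\xi,X\rangle|\leq\sqrt{2I(\xi;X)}\,\|X\|_2$.
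\item[(b)] \cite{GSV} $I(X;\sqrt tX+G)=\frac12\int_0^t\mmse_X\geq\frac t2\mmse_X(t)$ for $G$ independent of $X$.
\item[(c)] \cite{McC} If bounded random vectors $X,X'$ in $\R^n$ have finite entropy and are coupled optimally for the quadratic cost, then for $0\leq t\leq1$
$$
e^{\Ent((1-t)X+tX')/n}\geq(1-t)e^{\Ent(X)/n}+te^{\Ent(X')/n}.
$$
\item[(d)] A real random variable $\zeta$ with a density satisfies $\E|\zeta-a|\geq e^{\Ent(\zeta)}/(2e)$ for all $a\in\R$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{LC}
Let $X$ be an isotropic log-concave vector in $\R^n$.
\begin{enumerate}
\item[(a)] (Letwin \cite{Let}) For every unit vector $w$ we have $\big\|\E\langle X,w\rangle X\otimes X\big\|_{HS}^2\leq8$.
\item[(b)] (Guan \cite{Guan}; see \cite[Section 2]{KL}) For $t\geq 0$ we have $\mmse_X(t)\geq n-Cnt$.
\end{enumerate}
\end{proposition}

Finally, a centered real log-concave variable $\zeta$ satisfies $\mathbb P(\zeta\leq0)\geq1/e$ and $\|\zeta\|_{2p}\leq C\|\zeta\|_p$ for $p\geq1$. If its variance is $1$, then its density is at most $1$. See \cite{BGVV} for these facts and for Sudakov's inequality.

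\section{Introduction}

How badly can a convex body pack? For centrally symmetric discs this is Reinhardt's problem, recently solved by Xue \cite{Xue}. In $\R^3$ Ulam conjectured that the ball is the worst body. Aliev \cite{Ali} studied the dual forms of these two questions, which concern non-separable lattices. He solved the planar one and improved the estimate in space. Here we consider the packing question in high dimensions, with no symmetry assumption.

If no translate of $K$ can be added to a packing, then the corresponding translates of $K-K$ cover the space. Together with Proposition \ref{RS} this gives
\begin{equation}\label{trivial}
\delta(K)\geq\delta_T(K)\geq\frac{|K|}{|K-K|}\geq\binom{2n}{n}^{-1}\geq 2\cdot4^{-n}.
\end{equation}
Schmidt's refinement \cite{Sch} of the Minkowski--Hlawka theorem yields $\delta_L(K)\geq cn^{3/2}4^{-n}$. The best general estimate that we know in the literature is due to Schildkraut \cite{Schi}:
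$$
\delta_T(K)\geq cn^{3/2}(\log n)\,4^{-n}.
$$
More is known for special bodies, such as balls \cite{Kla} and superballs \cite{EOR}. For an arbitrary body, however, the base $4$ has not changed since 1957, and the general estimates make no use of rotations. We show that rotations lower the base.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that every convex body $K\subset\R^n$ satisfies
$$
\delta(K)\geq(4-c)^{-n}.
$$
This density is achieved by a periodic packing that uses only orientation-preserving motions.
\end{theorem}

The constant $c$ given by the proof is very small, and we do not compute it. The theorem says nothing new about symmetric bodies, for which \eqref{trivial} already gives $2^{-n}$, and it does not settle Ulam's conjecture.

A similar barrier $4^n$ in Hadwiger's covering problem was overcome in \cite{HSTV,CHMT} by showing that $K$ has a large symmetric part. This does not help with packings. Two translates of $K$ meet exactly when their difference lies in $K-K$, and for a simplex this set does have volume $4^{n-o(n)}|K|$. Using both $K$ and $-K$ in the argument for \eqref{trivial} gains at most a factor $2$. We need exponentially many orientations, any two of which exclude an exponentially smaller volume. The next theorem provides them.

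For an orthonormal system $e_1,\dots,e_k$ and $S\subset\{1,\dots,k\}$ put
$$
\sigma_Sx=x-2\sum_{i\in S}\langle x,e_i\rangle e_i.
$$

\begin{theorem}\label{refl}
For every sufficiently small $\beta>0$ and every $n\geq n_0(\beta)$ the following holds. Let $K\subset\R^n$ be an isotropic convex body with $|K-K|\geq e^{-\beta n}4^n|K|$. Let $H_1,\dots,H_\ell$ be mutually orthogonal subspaces of the same dimension $b$, where $\ell\leq\sqrt n$ and $\ell b\geq n/2$. Then there is an orthonormal system $e_1,\dots,e_k\in H_1\cup\dots\cup H_\ell$ with $k\geq\beta n/2$ such that
$$
|K-\sigma_SK|\leq e^{-\beta n}4^n|K|\qquad\text{whenever }\#S\geq k/4.
$$
\end{theorem}

Here is the idea. Passing from $K-K$ to $K-\sigma_SK$ replaces a few coordinates of $x_1-x_2$ by the same coordinates of $x_1+x_2$. If $K$ is nearly extremal in the Rogers--Shephard inequality, then a typical difference $x_1-x_2$ almost determines $x_1+x_2$, even when a few random coordinates of the difference are forgotten. So the new coordinates have less room to vary than the old ones.

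Section 3 contains a covering estimate for centroid bodies. In Section 4 we combine it with Dar's inequality to get a stable form of the Rogers--Shephard argument in terms of entropy. Theorem \ref{refl} is proved in Section 5. Its reflections are orthogonal in the isotropic position of $K$, which need not be the given position. In Section 6 we use the freedom in the choice of the $H_j$ to turn them into true isometries.

\section{Calculations}

\begin{notation}
In this section $X$ is uniformly distributed in an isotropic convex body in $\R^n$, and $Z_p=Z_p(X)$.
\end{notation}

The next lemma follows the method by which Eldan and Lehec \cite{EL} and Bizeul and Klartag \cite{BK} compare log-concave and Gaussian vectors. By allowing an additive error we avoid a factor depending on $n$.

\begin{lemma}\label{compare}
Let $T\subset B$ be finite, $\phi(x)=\max_{w\in T}\langle w,x\rangle$ and $0<\theta\leq1$. Then
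$$
\theta\,\E\phi(G)\leq\E\phi(X)+C\theta^{11}\sqrt n.
$$
\end{lemma}

\begin{proof}
Eldan's stochastic localization \cite{Eld} is a martingale $\mu_t$ of log-concave probability measures, starting at the law of $X$. Its barycenter $a_t$ and its positive definite covariance $A_t$ satisfy
$$
da_t=A_t^{1/2}dW_t,\qquad dA_t=A_t^{1/2}\Big(\sum_k\tau_k\,dW_t^k\Big)A_t^{1/2}-A_t\,dt.
$$
Here $W_t$ is a Brownian motion and $(\tau_k)_{ij}=\tau_{ijk}$ is the third moment tensor of $A_t^{-1/2}(x-a_t)$ under $\mu_t$. We use an eigenbasis of $A_t$, with eigenvalues $\lambda_i$. By It\^o's formula the drift of $\tr A_t^{-10}$ equals
$$
10\tr A_t^{-10}+5\sum_{i,j,k}\tau_{ijk}^2\sum_{l=0}^{10}\lambda_i^{-l}\lambda_j^{l-10}.
$$
The inner sum is at most $11(\lambda_i^{-10}+\lambda_j^{-10})$, and $\sum_{j,k}\tau_{ijk}^2\leq8$ by Proposition \ref{LC}(a). So the drift is at most $C\tr A_t^{-10}$. Stopping, Gr\"onwall's inequality and Fatou's lemma give $\E\tr A_t^{-10}\leq Cn$ for $t\leq1$.

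Let $\Sigma_t$ be obtained from $A_t^{1/2}$ by raising all eigenvalues smaller than $\theta$ to $\theta$, and let $\tilde a_t=\int_0^t\Sigma\,dW$. Since $\|\Sigma_t-A_t^{1/2}\|_{HS}^2\leq\theta^{22}\tr A_t^{-10}$, we have $\|\tilde a_1-a_1\|_2\leq C\theta^{11}\sqrt n$. The functions $\phi_t(x)=\E\phi(x+\theta\sqrt{1-t}\,G)$ are convex and $\Sigma_t^2\geq\theta^2\mathrm{Id}$, so $\phi_t(\tilde a_t)$ is a submartingale. Therefore
$$
\theta\,\E\phi(G)\leq\E\phi(\tilde a_1)\leq\E\phi(a_1)+C\theta^{11}\sqrt n.
$$
Finally, $\E\phi(a_1)\leq\E\phi(X)$ by Jensen's inequality.
\end{proof}

\begin{lemma}\label{cover}
For $2\leq p\leq n$, the ball of radius $c(p/n)^{1/20}\sqrt p$ is covered by $e^{Cp}$ translates of $Z_p$.
\end{lemma}

\begin{proof}
Let $1\leq q\leq n$, and suppose that $Z_q^\circ$ contains $\lceil e^q\rceil$ points with mutual distances in $[\varrho/4,2\varrho]$. Subtracting one of them we get a set $T\subset2Z_q^\circ\cap2\varrho B$. Then
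$$
\E\max_{w\in T}\langle w,X\rangle\leq2(\#T)^{1/q}\leq C,\qquad \E\max_{w\in T}\langle w,G\rangle\geq c\varrho\sqrt q,
$$
the latter by Sudakov's inequality. Lemma \ref{compare} gives $c\theta\varrho\sqrt q\leq C+C\theta^{11}\varrho\sqrt n$. Taking for $\theta$ a small constant multiple of $(q/n)^{1/20}$ we obtain
$$
\varrho\leq R(q):=C_0\,n^{1/20}q^{-11/20},
$$
where $C_0\geq1$ is absolute. Thus, if $\varrho>R(q)$, any subset of $Z_q^\circ$ lying in a ball of radius $\varrho$ is covered by at most $e^q$ balls of radius $\varrho/4$.

Apply this with $q=4^{-i}p$ and $\varrho=4^{i+1}R(p)>R(q)$, successively for $i=\lfloor\log_4p\rfloor,\dots,1,0$. We have $Z_p^\circ\subset Z_q^\circ\cap B$, and the first radius is at least $1$. Hence $Z_p^\circ$ is covered by $e^{2p}$ balls of radius $R(p)$. Proposition \ref{AMS} completes the proof.
\end{proof}

\section{The near-equality case}

\begin{notation}
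In Sections 4 and 5, $\beta$ is small, $n\geq n_0(\beta)$, and the constants $c,C$ do not depend on $\beta$. The body $K$ is isotropic and satisfies $|K-K|\geq e^{-\beta n}V$, where $V=4^n|K|$. We put
$$
\omega=\beta^{1/20},\qquad \Gamma=\Big\{\Big(x_1-x_2,\frac{x_1+x_2}2\Big):x_1,x_2\in K\Big\}.
$$
\end{notation}

The convex body $\Gamma\subset\R^{2n}$ is invariant under $(z,m)\mapsto(-z,m)$, and $|2\Gamma|=V|K|$. The fiber of $2\Gamma$ over $z$ is $L(z)=(2K-z/2)\cap(2K+z/2)$. The basic observation of Rogers and Shephard is that
\begin{equation}\label{lens}
(z,m)\in\Gamma\quad\Longrightarrow\quad m+K\subset L(z).
\end{equation}
It implies $\Ent(z)\leq\log V$ for every random point $(z,m)$ of $\Gamma$. We need a version in which $z$ may be perturbed and which gains from any freedom left in $m$.

\begin{proposition}\label{key}
Let $0<s\leq\beta^{1/3}$ and $\lambda=\sqrt{1+s^2}$. Let a random point $(z,m)\in\Gamma$, bounded random vectors $u,r$ and a standard Gaussian $G$ have an arbitrary joint distribution. Put $y=s(m-r)+\lambda G$. Then
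\begin{multline*}
\Ent(u,y)-\Ent(\lambda G)+s\lambda\,\E\langle G,r\rangle\\
\leq\log V+C\beta n+s^2\big(\|r\|_2^2+\sqrt n\,\|r\|_2\big)+\frac{C\sqrt n}{\omega}\,\big\|\E[z-u\mid u,y]\big\|_2.
\end{multline*}
\end{proposition}

The proof takes three lemmas. Let $K_0=K\cap2\sqrt nB$, so that $|K_0|\geq\frac34|K|$. Let $X_0$ be uniform in $K_0$ and put
$$
\cN=Z_{\beta n}(X_0-\E X_0).
$$
The one-dimensional marginals of $X_0$ have densities at most $4/3$, so its covariance is at least $c\,\mathrm{Id}$. Lemma \ref{cover}, applied to an isotropic image of $K_0$, shows that
\begin{equation}\label{coverN}
c\,\omega\sqrt{\beta n}\,B\ \text{ is covered by }e^{C\beta n}\text{ translates of }\cN.
\end{equation}

\begin{lemma}\label{shift}
For every $w\in\R^n$ there is $v\in\R^n$ such that
$$
2\langle w,v\rangle\leq-h_\cN(w)\qquad\text{and}\qquad|K_0\cap(K_0+v)|^{1/n}\geq(1-C\sqrt\beta)|K|^{1/n}.
$$
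\end{lemma}

\begin{proof}
Assume $w\neq0$ and put $\zeta(x)=\langle w,x-\E X_0\rangle$. The Paley--Zygmund inequality for $|\zeta(X_0)|^{\beta n}$ gives $\mathbb P(|\zeta(X_0)|\geq h_\cN(w)/2)\geq e^{-C\beta n}$. So for a suitable sign both bodies
$$
K_1=K_0\cap\{\pm\zeta\geq h_\cN(w)/2\},\qquad K_2=K_0\cap\{\pm\zeta\leq0\}
$$
have volume at least $e^{-C\beta n}|K|$. Let $v$ maximize $|K_1\cap(K_2+v)|$, and write the maximum as $t^n|K|$. Since $K_1+K_2\subset2K$, Proposition \ref{Dar} gives $2\geq t+e^{-2C\beta}/t$. Hence $(1-t)^2\leq2C\beta$. The intersection is non-empty, so $2|\langle w,v\rangle|\geq h_\cN(w)$. Replacing $v$ by $-v$ if necessary does not change $|K_0\cap(K_0+v)|$.
\end{proof}

Let $(Z,M)$ be uniform in $2\Gamma$ and $Y=sM+G_1$, where $G_1$ is an independent standard Gaussian. With $\gamma$ the standard Gaussian density, the pair $(Z,Y)$ has density
$$
\rho(z,y)=\frac1{V|K|}\int_{L(z)}\gamma(y-sm)\,dm.
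$$
This function is log-concave. In the variable $z$ it is compactly supported and Lipschitz, with a Lipschitz constant that is integrable in $y$. Put $f=\log\rho$.

\begin{lemma}\label{grad}
$\E\,h_\cN\big(\nabla_zf(Z,Y)\big)\leq C\sqrt\beta\,n$.
\end{lemma}

\begin{proof}
We first estimate $\Ent(Z)$. The density $g$ of $Z$ is log-concave, and $g\geq1/V$ on $K-K$ by \eqref{lens}. By Pr\'ekopa's theorem the function $t\mapsto t^n\int g^t=\int g(x/t)^tdx$ is log-concave. Its logarithmic derivative at $t=1$ is $n-\Ent(Z)$. For $\varepsilon=\sqrt\beta$ we get
$$
\varepsilon\log V-\beta n\leq\log\int g^{1-\varepsilon}\leq\varepsilon\Ent(Z)+\varepsilon^2n.
$$
Thus $\Ent(Z)\geq\log V-2\sqrt\beta\,n$, and
\begin{equation}\label{condent}
\Ent(M\mid Z,Y)\leq\Ent(M\mid Z)\leq\log|K|+2\sqrt\beta\,n.
\end{equation}

Now condition on $(Z,Y)=(z,y)$, a point where $f$ is differentiable. Choose $v$, measurably, by Lemma \ref{shift} for $w=\nabla_zf(z,y)$. The body $Q=(2K_0-v)\cap(2K_0+v)$ satisfies
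$$
Q\subset L(2v)\cap2K_0,\qquad|Q|^{1/n}\geq2(1-C\sqrt\beta)|K|^{1/n}.
$$
Let $\mu$ be the conditional law of $M$, and let $M'$ be uniform in $Q$ and optimally coupled with $M$. Up to an additive constant, $f(z,y)$ is the maximum of $\Ent(m)-\frac12\E|y-sm|^2$ over random points $m\in L(z)$, and the maximum is attained at $\mu$. The point $(1-t)M+tM'$ lies in $L((1-t)z+2tv)$. Using it as a competitor there, applying Proposition \ref{info}(c) and letting $t\to0$, we obtain
$$
\langle\nabla_zf,2v-z\rangle\geq n\big(|Q|^{1/n}e^{-\Ent(\mu)/n}-1\big)+s\,\E\big[\langle G_1,M'-M\rangle\mid Z=z,Y=y\big].
$$
Take expectations. Integration by parts gives $\E\langle\nabla_zf,Z\rangle=-n$, and $\E\langle G_1,M\rangle=0$. By \eqref{condent} and Jensen's inequality the first term on the right has mean at least $n-C\sqrt\beta\,n$. Hence
\begin{equation}\label{almost}
\E\,h_\cN(\nabla_zf)\leq C\sqrt\beta\,n-s\,\E\langle G_1,M'\rangle.
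\end{equation}

Given $(Z,Y)$, let $M''$ be uniform in $Q$ and independent of $M$. Then $\E\langle Y,M'\rangle=\E\langle Y,M''\rangle$, so
$$
\E\langle G_1,M'\rangle=\E\langle G_1,M''\rangle+s\,\E\langle M,M''-M'\rangle.
$$
Here $\|M\|_2=\sqrt{2n}$ and $|M'|,|M''|\leq4\sqrt n$. Also
$$
I(G_1;M'')\leq I(Z,Y;M'')\leq\log|2K|-\E\log|Q|\leq C\sqrt\beta\,n.
$$
By Proposition \ref{info}(a), $|\E\langle G_1,M'\rangle|\leq C(\beta^{1/4}+s)n$. Since $s\leq\beta^{1/3}$, the lemma follows from \eqref{almost}.
\end{proof}

\begin{lemma}\label{sup}
For $t\geq0$ let $\rho_t(u,y)=\sup_{|v|\leq t}\rho(u+v,y)$. Then $\log\int\rho_t\leq C\beta n+Ct\sqrt n/\omega$.
\end{lemma}

\begin{proof}
The function $\Phi(t)=\iint\sup_{v\in t\cN}\rho(u+v,y)\,du\,dy$ is log-concave on $[0,\infty)$ by Pr\'ekopa's theorem. We have $\Phi(0)=1$, and by dominated convergence and Lemma \ref{grad},
$$
\Phi'(0)=\int h_\cN(\nabla_z\rho)\leq C\sqrt\beta\,n.
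$$
So $\Phi(t)\leq e^{Ct\sqrt\beta n}$. By \eqref{coverN}, $\int\rho_t\leq e^{C\beta n}\,\Phi\big(Ct/(\omega\sqrt{\beta n})\big)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $a=C\sqrt n/\omega$ with $C$ large, and $\tilde\rho=\sum_{t=0}^\infty e^{-at}\rho_t$. By Lemma \ref{sup}, $\int\tilde\rho\leq2e^{C\beta n}$. Put $\bar v=\E[z-u\mid u,y]$. The term with $t=\lceil|\bar v|\rceil$ and the concavity of $f$ give
$$
\log\tilde\rho(u,y)+a(|\bar v|+1)\geq f(u+\bar v,y)\geq\E[f(z,y)\mid u,y].
$$
Let $p$ be the density of $Y_0=sX+G_1$, where $X$ is uniform in $K$ and independent of $G_1$. By \eqref{lens}, $f(z,y)\geq\log p(g)-\log V$, where $g=y-sm=\lambda G-sr$. Since $\Ent(u,y)\leq\log\int\tilde\rho-\E\log\tilde\rho(u,y)$ and $a\leq\beta n$ for large $n$, we get
\begin{equation}\label{key1}
\Ent(u,y)\leq\log V+C\beta n+a\|\bar v\|_2-\E\log p(g).
\end{equation}

It remains to estimate the last term. The function $\psi(x)=\log p(x)+|x|^2/2$ is convex, and $\nabla\psi(Y_0)=s\,\E[X\mid Y_0]$ has $L^2$-norm at most $s\sqrt n$. So $\E\psi(g)\geq\E\psi(Y_0)-s\sqrt n\,\|g-Y_0\|_2$ for any coupling of $g$ and $Y_0$. We have $\E|Y_0|^2=\lambda^2n$, hence $\Ent(Y_0)\leq\Ent(\lambda G)$, and therefore
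\begin{equation}\label{key2}
-\E\log p(g)\leq\Ent(\lambda G)-s\lambda\,\E\langle G,r\rangle+\tfrac12s^2\|r\|_2^2+s\sqrt n\,\|g-Y_0\|_2.
\end{equation}
By Propositions \ref{info}(b) and \ref{LC}(b), the relative entropy of $Y_0$ with respect to $\lambda G$ is
$$
\frac n2\log(1+s^2)-\frac12\int_0^{s^2}\mmse_X\leq Cs^4n.
$$
By Proposition \ref{info}(a) the coupling can be chosen with $\|g-Y_0\|_2\leq Cs^2\sqrt n+s\|r\|_2$. Since $s^3\leq\beta$, the proposition follows from \eqref{key1} and \eqref{key2}.
\end{proof}

\section{Proof of Theorem \ref{refl}}

A vector lying in a random subspace has a small conditional mean, unless the condition says much about the subspace.

\begin{lemma}\label{generic}
Let $H_1,\dots,H_\ell\subset\R^n$ be mutually orthogonal subspaces of dimension $b$. Let $F_j\subset H_j$ be independent uniformly distributed subspaces of dimension $d\leq2\beta b$, and put $F=(F_1,\dots,F_\ell)$. If random vectors $v_j\in F_j$ satisfy $|v_j|^2\leq\tau$, then for any random variable $\cY$
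$$
\Big\|\E\Big[\sum_jv_j\;\Big|\;\cY\Big]\Big\|_2^2\leq\frac{4\tau}b\big(\beta n+I(F;\cY)\big).
$$
\end{lemma}

\begin{proof}
Let $w_j(\cY)\in H_j$ be a unit vector in the direction of $\E[v_j\mid\cY]$. The left side is at most $\tau\sum_j\E|P_{F_j}w_j|^2$. For a fixed unit vector $w\in H_j$, the product of $|P_{F_j}w|^2$ and an independent $\chi_b^2$ variable has the law $\chi^2_d$. By Jensen's inequality $\E\exp(b|P_{F_j}w|^2/4)\leq2^{d/2}$. The variational principle now gives
$$
\frac b4\sum_j\E|P_{F_j}w_j|^2\leq I(F;\cY)+\frac{\ell d}2\log2\leq I(F;\cY)+\beta n.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{refl}]
Put $\Lambda=\log(1/\beta)$, $d=\lceil\beta b\rceil$ and $k=\ell d$. Since $b\geq\sqrt n/2$, for large $n$ we have $2\leq d\leq2\beta b$ and $\beta n/2\leq k\leq2\beta n$. Let $\be=(e_1,\dots,e_k)$ consist of independent uniformly distributed orthonormal $d$-frames in $H_1,\dots,H_\ell$. Denote their spans by $F_1,\dots,F_\ell$.

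Suppose that the theorem fails. Then for every $\be$ there is a set $S$ with $\#S\geq k/4$ and $|K-\sigma_SK|>e^{-\beta n}V$. Let $S=S(\be)$ be the first such set in some fixed order. Let $P$ be the orthogonal projection onto the span of $\{e_i:i\in S\}$, and put $\bar k=\E\,\#S\in[\beta n/8,2\beta n]$. We apply Proposition \ref{key} twice and reach a contradiction.

\medskip\noindent\emph{Step 1: the first application.}
Given $\be$, let $W$ be uniform in $K-\sigma_SK$. Choose $(z,m)\in\Gamma$ as a measurable function of $(\be,W)$ so that
$$
W=(z-Pz)+2Pm.
$$
Let $v=\omega\sum_{i\in S}t_ie_i$, where the $t_i$ are uniform in $[-1,1]$, independent of each other and of $(\be,W)$. Put $u=z+v$. Given $\be$, the pair $(u,2Pm)$ consists of the same coordinates as $(W,Pu)$. Given also $W$, the vector $Pu$ is uniform in a cube with side $2\omega$. Hence
\begin{equation}\label{A1}
\Ent(u\mid\be)+\Ent(Pm\mid u,\be)=\Ent(W\mid\be)+\bar k\log\omega\geq\log V-\beta n+\bar k\log\omega.
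\end{equation}

Let $s=\beta^{1/3}$ and $y=sm+\lambda G_0$, with a new independent standard Gaussian $G_0$. Put
$$
J=I(\be;u,y),\qquad J'=I(m;y\mid u,\be).
$$
By the chain rule, $\Ent(u,y)-\Ent(\lambda G_0)=J+J'+\Ent(u\mid\be)$. Apply Proposition \ref{key} with $r=0$. It shows that $J$ is finite, and by Lemma \ref{generic} with $\tau=\omega^2d$ its last term is at most $C\sqrt{\beta n(\beta n+J)}\leq C\beta n+J/2$. Thus
\begin{equation}\label{A2}
J/2+J'+\Ent(u\mid\be)\leq\log V+C\beta n.
\end{equation}

The marginal of the uniform measure on $K$ on the range of $P$ is isotropic, so its density has maximum at least $(2\pi e)^{-\#S/2}$. By Proposition \ref{RS},
$$
|PK|\leq\binom n{\#S}(2\pi e)^{\#S/2}\leq e^{C\Lambda\beta n}.
$$
As $m\in K$, this gives $\Ent(Pm\mid u,\be)\leq C\Lambda\beta n$. From \eqref{A1} and \eqref{A2} we now obtain
\begin{equation}\label{A3}
\Ent(u)\geq\Ent(u\mid\be)\geq\log V-C\Lambda\beta n,\qquad J+J'\leq C\Lambda\beta n,
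\end{equation}
and also
\begin{equation}\label{A4}
\Ent(Pm\mid u,y,\be)\geq\Ent(Pm\mid u,\be)-J'\geq\bar k\log\omega-C\beta n\geq\bar k\log(c\omega).
\end{equation}
Put $\hat m=\E[m\mid u,y]$ and $r=m-\hat m$. We have $I(m;y\mid u)\leq J+J'$. So Proposition \ref{info}(b), applied conditionally on $u$, gives
\begin{equation}\label{A5}
\|r\|_2\leq C\sqrt{\Lambda\beta n}/s=C\beta^{1/6}\sqrt{\Lambda n}.
\end{equation}

\medskip\noindent\emph{Step 2: a Gaussian vector correlated with $r$.}
Let $m_i=\langle m,e_i\rangle$. For $i\in S$ consider the law of $m_i$ given $(u,y,\be)$ and all $m_l$ with $l\in S$, $l<i$. It has a density. Let $\varepsilon_i=\pm1$ according as $m_i$ is above or below a median of this law. For $i\notin S$ let $\varepsilon_i$ be a new independent random sign. Then $(\varepsilon_1,\dots,\varepsilon_k)$ is uniform in $\{\pm1\}^k$ and independent of $(u,y,\be)$. By Proposition \ref{info}(d), Jensen's inequality, the chain rule and \eqref{A4},
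$$
\E\sum_{i=1}^k\varepsilon_im_i\geq\frac{\bar k}{2e}\exp\big(\Ent(Pm\mid u,y,\be)/\bar k\big)\geq c\,\omega\beta n.
$$
Define
$$
\theta_j=d^{-1/2}\sum_{e_i\in H_j}\varepsilon_ie_i,\qquad\xi=\xi_0+\sum_{j=1}^\ell\kappa_j\theta_j.
$$
Here the $\kappa_j$ are new independent $\chi_b$ variables, and $\xi_0$ is a new standard Gaussian in the orthogonal complement of $H_1+\dots+H_\ell$. The vector $\xi$ is standard Gaussian in $\R^n$. Given $\xi$, the subspaces $F_j\cap\theta_j^\perp$ are independent and uniform in $H_j\cap\theta_j^\perp$. Since $\E[\xi\mid u,y]=0$ and $\E\kappa_j\geq c\sqrt b$,
\begin{equation}\label{B1}
\E\langle\xi,r\rangle=\E\langle\xi,m\rangle\geq c\,\omega\sqrt\beta\,n.
\end{equation}

\medskip\noindent\emph{Step 3: averaging over the frame.}
Let $\alpha_j$ be the number $\langle v,\theta_j\rangle$ rounded towards zero to an integer. Put $\alpha=(\alpha_1,\dots,\alpha_\ell)$ and
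$$
A=b^{-1/2}\sum_j\alpha_jP_{H_j},\qquad v^\perp=v-\sum_j\langle v,\theta_j\rangle\theta_j,\qquad\cY=(u,y,\alpha).
$$
We have $|\alpha_j|\leq\omega\sqrt d$ and $\E(\kappa_j-\sqrt b)^2\leq C$. Hence
\begin{equation}\label{B2}
\|A\|_{op}\leq2\omega\sqrt\beta,\qquad\|v-A\xi-v^\perp\|_2\leq C\sqrt\ell\leq\omega\beta\sqrt n.
\end{equation}
The variable $\alpha$ takes at most $(2n+1)^\ell\leq e^{\beta n}$ values. The family consisting of the signs, the $\kappa_j$ and $\xi_0$ is independent of $(u,y,\be)$. Therefore
$$
I(\xi;\cY)+I(F;\cY\mid\xi)=I(F,\xi;\cY)\leq J+\beta n\leq C\Lambda\beta n.
$$
This has two consequences. First, Lemma \ref{generic}, applied conditionally on $\xi$ to the subspaces $F_j\cap\theta_j^\perp$, gives
\begin{equation}\label{B3}
\big\|\E[v^\perp\mid\cY,\xi]\big\|_2\leq C\omega\beta\sqrt{\Lambda n}.
\end{equation}
Second, Proposition \ref{info}(a) gives a standard Gaussian $G$ independent of $\cY$ such that
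\begin{equation}\label{B4}
\|G-\xi\|_2\leq C\sqrt{\Lambda\beta n}.
\end{equation}
Given $(\cY,\xi)$, this vector is independent of all the variables introduced before.

Let $(\bar z,\bar m)=\E[(z,m)\mid\cY,G]$. By convexity this is a point of $\Gamma$. We can write
$$
\bar z=u-AG-\zeta,\qquad\bar m=\hat m+\bar r,
$$
where $\zeta=\E[v-AG\mid\cY,G]$ and $\bar r=\E[r\mid\cY,G]$. By \eqref{B2}--\eqref{B4} and \eqref{A5},
\begin{equation}\label{B5}
\|\zeta\|_2\leq C\omega\beta\sqrt{\Lambda n},\qquad\|\bar r\|_2\leq C\beta^{1/6}\sqrt{\Lambda n}.
\end{equation}
By \eqref{A5}, \eqref{B1} and \eqref{B4}, for small $\beta$,
\begin{equation}\label{B6}
\E\langle G,\bar r\rangle=\E\langle G,r\rangle\geq c\,\omega\sqrt\beta\,n-C\Lambda\beta^{2/3}n\geq\tfrac c2\,\omega\sqrt\beta\,n.
\end{equation}

\medskip\noindent\emph{Step 4: the second application.}
The term $AG$ is too large to be treated as an error, so we cancel it by the symmetry of $\Gamma$. Let $\cY'=(u',y',\alpha)$ have the same law as $\cY$ and the same last component. We choose it so that, given $\alpha$, the vectors $u$ and $-u'$ are optimally coupled, and so that $(\cY,\cY')$ is independent of $G$. The vectors $\bar z,\bar m,\hat m,\bar r,\zeta$ are functions of $(\cY,G)$. We mark with a prime the same functions of $(\cY',G)$. Put
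$$
z^*=\frac{\bar z-\bar z'}2,\qquad m^*=\frac{\bar m+\bar m'}2,\qquad u^*=\frac{u-u'}2,\qquad r^*=\frac{\bar r+\bar r'}2.
$$
Then $(z^*,m^*)\in\Gamma$. Since $A$ depends only on $\alpha$, we have $z^*-u^*=(\zeta'-\zeta)/2$. By Proposition \ref{info}(c) and \eqref{A3},
$$
\Ent(u^*)\geq\Ent(u^*\mid\alpha)\geq\Ent(u\mid\alpha)\geq\Ent(u)-\beta n\geq\log V-C\Lambda\beta n.
$$

Apply Proposition \ref{key} to $z^*,m^*,u^*,r^*,G$, this time with $s=\beta^{5/12}$. The vector $y^*=s(\hat m+\hat m')/2+\lambda G$ satisfies $\Ent(u^*,y^*)\geq\Ent(u^*)+\Ent(\lambda G)$, because $G$ is independent of $(\cY,\cY')$. With \eqref{B5} and \eqref{B6} we get
$$
c\,s\,\omega\sqrt\beta\,n\leq C\Lambda\beta n+Cs^2\Lambda\beta^{1/6}n+C\sqrt\Lambda\,\beta n.
$$
This reads $\beta^{29/30}\leq C\beta\log(1/\beta)$, which is false for small $\beta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We arrange the copies of $K$ in parallel columns, so that only a projection of $K$ has to be reflected. Columns of differently oriented bodies also appear in the ellipsoid packings of Bezdek and Kuperberg \cite{BeKu}. Our choice of the projection extends the familiar fact that an ellipsoid has a round projection of half its dimension.

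\begin{lemma}\label{greedy}
Let $L_1,\dots,L_M$ be convex bodies in a Euclidean space, and suppose that $\frac1M\sum_i|L_j-L_i|\leq U$ for every $j$. Then there is a periodic packing by translates of these bodies with at least $1/U$ bodies per unit volume.
\end{lemma}

\begin{proof}
In a large flat torus take a packing to which no translate of any $L_i$ can be added. Suppose that it has $q_j$ translates of $L_j$ per unit volume. For each $i$ the sets $x+L_j-L_i$, where $x+L_j$ runs over the packing, cover the torus. So $\sum_jq_j|L_j-L_i|\geq1$. Averaging over $i$ gives $U\sum_jq_j\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small absolute constant $\beta$ and put $V=4^n|K|$. It suffices to find a packing of density at least $e^{cn}4^{-n}$. If $n$ is bounded by an absolute constant, or if $|K-K|<e^{-\beta n}V$, it is given by Lemma \ref{greedy} with one body, as in \eqref{trivial}. So let $n$ be large and $|K-K|\geq e^{-\beta n}V$.

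Affine maps preserve density. We may therefore assume that $K$ is isotropic, provided that congruence is understood with respect to some other Euclidean norm $\langle Tx,x\rangle^{1/2}$. Volumes and orthogonality still refer to the standard structure.

Let $b=\lfloor\beta^2n\rfloor$, $\ell=\lfloor n/b\rfloor-1$ and $\nu=n-\ell b$, so that $b\leq\nu<2b$. Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $T^{-1}$. The numbers $\mu_i=\lambda_{b\lceil i/b\rceil}$, $1\leq i\leq\ell b$, satisfy $\lambda_i\geq\mu_i\geq\lambda_{i+\nu}$. By Proposition \ref{FP} there is an orthogonal sum $H=H_1\oplus\dots\oplus H_\ell$ with $\dim H_j=b$ such that $R=P_HT^{-1}|_H$ acts as a scalar on each $H_j$. Put $N=H^\perp$. By the Schur complement formula,
$$
\min_{w\in N}\langle T(x+w),x+w\rangle=\langle R^{-1}x,x\rangle\qquad(x\in H).
$$

Take $e_1,\dots,e_k$ from Theorem \ref{refl}. Each $\sigma_S|_H$ is orthogonal and commutes with $R$, so it is an isometry of this quotient norm on $H\cong\R^n/N$. The quotient is isometric to the $T$-orthogonal complement of $N$. Hence there is a linear $T$-isometry $g_S$ which fixes $N$ pointwise and satisfies $P_Hg_S=\sigma_SP_H$. Its determinant is $(-1)^{\#S}$.

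A Hamming ball of radius $k/4$ contains at most $2^ke^{-k/8}$ points. So we can choose greedily a family $\mathcal C$ of subsets of $\{1,\dots,k\}$ of even size, with pairwise symmetric differences of size at least $k/4$, such that $\#\mathcal C\geq\frac12e^{k/8}\geq\frac12e^{\beta n/16}$. Put
$$
L_S=P_Hg_SK=\sigma_SP_HK,\qquad a=\max_x|K\cap(x+N)|.
$$
Each body $K-\sigma_SK$ contains a translate of $K$. By Proposition \ref{RS},
$$
|L_S-L_{S'}|=\big|P_H(K-\sigma_{S\triangle S'}K)\big|\leq\frac1a\binom n\nu|K-\sigma_{S\triangle S'}K|.
$$
For $S,S'\in\mathcal C$ the last volume is at most $V$ if $S=S'$, and at most $e^{-\beta n}V$ otherwise. So Lemma \ref{greedy} gives a periodic packing of $H$ by translates of the bodies $L_S$, $S\in\mathcal C$, with at least $1/U$ bodies per unit volume, where
$$
U=\frac3a\binom n\nu e^{-\beta n/16}V.
$$

Next we fill the columns. Let $\|\cdot\|$ be the norm with unit ball $D=K-K$. For $w\in D$ the set $K\cap(K+w)$ contains a translate of $(1-\|w\|)K$. Integrating over $N$ we get
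$$
\binom{n+\nu}\nu^{-1}|D\cap N|\,|K|\leq\int_N|K\cap(K+w)|\,dw\leq a|K|.
$$
By Lemma \ref{greedy} for the single body $\frac12D\cap N$, there is a periodic set $\Pi\subset N$ with at least $1/|D\cap N|$ points per unit volume, whose points are at mutual $\|\cdot\|$-distances at least $1$. Then $K+\Pi$ is a packing, and so is $g_SK+\Pi=g_S(K+\Pi)$.

Over each member $x+L_S$ of the packing in $H$ place the column $x+g_SK+\Pi$. Different columns have non-overlapping projections to $H$. We obtain a periodic packing of $\R^n$ by images of $K$ under orientation-preserving $T$-isometries. Its density is at least
$$
\frac{|K|}{U\,|D\cap N|}\geq\frac{e^{\beta n/16}}{3\binom n\nu\binom{n+\nu}\nu}\,4^{-n}.
$$
Since $\nu\leq2\beta^2n$, the denominator is at most $\exp(C\beta^2n\log(1/\beta))$. For small $\beta$ the density is therefore at least $e^{\beta n/20}4^{-n}$.
\end{proof}

\end{document}
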